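\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\Fp}{{\mathbb F}_p}
\newcommand{\Zp}{{\mathbb Z}_p}

\begin{document}

\title[Complete exponential sums beyond the Weil range]{A saving of $p/d^2$ for complete exponential sums \\ beyond the Weil range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complete exponential sum modulo a prime $p$ of any polynomial of degree $d$, where $\sqrt p\le d\le cp/\log^2p$, saves a proportion $p/d^2$ of the trivial bound, up to logarithms. We deduce bounds for sums to prime power and general moduli.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

For a prime $p$ and a polynomial $f\in{\mathbb Z}[X]$ of degree $d$, put
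$$
S_m(f)\ =\ p^{-m}\sum_{x=0}^{p^m-1}e^{2\pi i f(x)/p^m}.
$$
When $d$ is fixed these sums are well understood. They are controlled by the bounds of Hua \cite{H} and of Loxton and Vaughan \cite{LV}, and more precisely by Wright's $H$ and $J$ functionals \cite{W}. Wright's analysis ends with a sum over the finite field $\Fp$, to which the Weil bound
\begin{equation}\label{weil}
|S_1(f)|\ \le\ (d-1)\,p^{-1/2}
\end{equation}
is applied. If we want estimates which are uniform in the degree, then this last sum is the whole difficulty, since \eqref{weil} says nothing once $d>\sqrt p+1$.

For monomials and sparse polynomials one can go far beyond $\sqrt p$; see \cite{BGK} and \cite{B}. For a general polynomial, the standard substitute for \eqref{weil} is a bound of the form $|S_1(f)|\le 1-c/d^2$, which uses only that $f$ takes each value at most $d$ times. See \cite[Section 5]{CKOSW} for recent explicit versions. Our main result gains a factor of $p$ over this, up to logarithms. Set
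$$
\kappa\ =\ 1+\frac{d^2}{p}\,\frac{\log p}{\log(p/d)}.
$$

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. If $p$ is a prime and $f\in\Fp[X]$ has degree $1\le d\le c\,p/\log^2p$, then
\begin{equation}\label{main-bound}
|S_1(f)|\ \le\ 1-\frac{c}{\kappa\log 2\kappa}.
\end{equation}
In particular, when $d\ge\sqrt p/4$ we have
\begin{equation}\label{main-simple}
1-|S_1(f)|\ \gtrsim\ \frac{p}{d^2\log^2p}.
\end{equation}
\end{theorem}

If $d\le A\sqrt p$, then $\kappa\lesssim_A1$ and \eqref{main-bound} saves a constant, however large $A$ may be. If $\sqrt p\le d\le p^{1-\epsilon}$, the saving is $\gtrsim_\epsilon p/(d^2\log p)$.

Some upper bound on $d$ is needed: for $f(x)=x^{(p-1)/2}$ we have $|S_1(f)|=1-O(p^{-2})$. It also matters that the field is prime. Over the field with $q=p^2$ elements, $ax^{p+1}$ has degree $\sqrt q+1$, and its sum has no cancellation at all if $a$ has trace zero. We do not claim that \eqref{main-bound} is sharp. In particular our argument does not give a constant saving when $d=p^{1/2+\epsilon}$.

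Applying Theorem \ref{main} to every nonzero multiple of $f$, we obtain an asymptotic formula in the polynomial Waring problem modulo $p$. The saving $c/d^2$ would require about $d^2\log p$ summands.

\begin{corollary}\label{waring}
Let $f$ be as in Theorem \ref{main}. If $s\ge C(1+d^2/p)\log^3p$, then for each $a\in\Fp$ the equation $f(x_1)+\cdots+f(x_s)=a$ has $p^{s-1}(1+O(p^{-1}))$ solutions in $\Fp^s$.
\end{corollary}

\subsection*{Prime powers and general moduli}

The Weil bound gives $|S_1(f)|\le p^{-1/d}$ only for $p$ larger than about $d^2$. Theorem \ref{main} lowers this threshold almost to $d$, and the conclusion persists for all powers of $p$.

\begin{theorem}\label{powers}
Let $d\ge2$ and $p\ge Cd\log^3d$. If $f\in{\mathbb Z}[X]$ has degree at most $d$ and is nonconstant modulo $p$, then $|S_m(f)|\le p^{-m/d}$ for every $m\ge1$.
\end{theorem}

Equality holds for $f(x)=x^d$ when $d\,|\,m$, and the example above shows that the inequality fails for large primes $p=2d+1$.

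Let ${\mathcal C}(d)$ be the least constant in Hua's inequality
$$
\Bigl|\sum_{x=0}^{q-1}e^{2\pi if(x)/q}\Bigr|\ \le\ {\mathcal C}(d)\,q^{1-1/d},
$$
where $f(x)=a_dx^d+\cdots+a_1x$ and $\gcd(a_1,\ldots,a_d,q)=1$. Stechkin \cite{Ste} proved ${\mathcal C}(d)\le\exp(d+O(d/\log d))$; see \cite{C} for recent explicit bounds of this size.

\begin{corollary}\label{hua}
For $d\ge2$, we have $d/e\le{\mathcal C}(d)\le\exp(C\log^3d)$.
\end{corollary}

\subsection*{The method}

If $|S_1(f)|\ge1-\eta$, then a sum of $M\approx1/\eta$ nearly independent copies of $f$ still takes most of its values in a short interval. We arrange that this remains true when the $i$th copy is shifted by an arbitrary $b_i\in\Fp$. Stepanov's method \cite{Stp} then gives a relation for the whole family whose degree in $b$ is about $d^2$, almost independently of $M$. On the other hand, the Lefschetz property of the ring $\Fp[b]/(b_1^p,\ldots,b_M^p)$ forces this degree to be $\gtrsim Mp$. Hence $M$ is at most about $d^2/p$.

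Two ingredients are adapted from recent work on the polynomial method. The backward Taylor expansion in Section \ref{first}, and the use of weighted monomials in many derivatives, come from the list decoding algorithm of Brakensiek, Chen, Putterman, Zhang and Zheng \cite{BCPZZ}. Lemma \ref{lines} is a multiplicity estimate on parallel lines, of the kind used by Lewko \cite{L} for the Szemer\'edi--Trotter theorem in arbitrary fields.

\subsection*{Structure of the paper}
Section \ref{prelim} contains some algebraic preliminaries. In Section \ref{deduce} we derive Theorem \ref{powers} and Corollary \ref{hua} from Theorem \ref{main}. Section \ref{structure} states the key proposition on families of polynomials, and Section \ref{proof-main} derives Theorem \ref{main} from it. The proposition is proved in Sections \ref{first} and \ref{final}. The two lemmas of Section \ref{prelim} are proved in Sections \ref{lef-proof} and \ref{lines-proof}.

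\subsection*{Notation}
We write $A\lesssim B$, $B\gtrsim A$ or $A=O(B)$ if $|A|\le CB$. Here and elsewhere $C$ is a large absolute constant; any dependence on a parameter is shown by a subscript. For $x\in\Fp$ we put $\psi(x)=e^{2\pi ix/p}$, and $\|x\|$ is the distance from $x/p$ to the nearest integer.

\section{Algebraic preliminaries}\label{prelim}

The Hasse derivatives $G^{[j]}$ of a polynomial $G$ over a commutative ring are defined by $G(x+h)=\sum_jG^{[j]}(x)h^j$.

Write $b=(b_1,\ldots,b_M)$. The ring of $\Fp$-valued functions on $\Fp^M$ is
$$
{\mathcal F}\ =\ \Fp[b]/(b_1^p-b_1,\ldots,b_M^p-b_M).
$$
The degree of a function is the least total degree of a polynomial representing it. The associated graded ring is
$$
{\mathcal A}\ =\ \bigoplus_{j\ge0}{\mathcal A}_j\ =\ \Fp[b]/(b_1^p,\ldots,b_M^p).
$$
Thus a function of degree at most $j$ has a class in ${\mathcal A}_j$. This class is nonzero exactly when the degree equals $j$, and classes multiply when functions do.

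\begin{lemma}\label{lefschetz}
Suppose $M\le\delta\le p/4$. Then multiplication by $b_1^\delta+\cdots+b_M^\delta$ is injective on ${\mathcal A}_j$ for every $j\le Mp/4$.
\end{lemma}

\begin{lemma}\label{lines}
Let $R\in\Fp[u,y]$ be nonzero, with $\deg_uR\le B$, $\deg_yR\le Y$ and $B+Y<p$. If $u^E$ divides $R(u,a+u)$ for $N$ distinct values $a\in\Fp$, then
$$
(N-B)E\ \le\ 2BY+Y+BN.
$$
\end{lemma}

The proofs are given at the end of the paper.

\section{Proof of Theorem \ref{powers} and Corollary \ref{hua}}\label{deduce}

In this section we assume Theorem \ref{main}. Fix $d\ge2$ and call $p$ {\it large} if $p\ge Cd\log^3d$. Then $p\ge C'd\log^3p$, where $C'$ tends to infinity with $C$. We first note that
\begin{equation}\label{level-one}
|S_1(g)|\ \le\ p^{-1/n}
\end{equation}
if $p$ is large and $g\in\Fp[X]$ has degree $1\le n\le d$. For $n\le2$ this is \eqref{weil}. For $3\le n\le\sqrt p/4$ it follows from \eqref{weil}, since $(n-1)^{2n/(n-2)}\le16n^2$. For $n>\sqrt p/4$, \eqref{main-simple} gives $|S_1(g)|\le1-(\log p)/n$, which suffices.

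We pass to higher powers by Hua's recursion. Since we will multiply over all primes, we cannot afford to lose a constant at each prime. Set $\Lambda_p=30(\log p)/p$.

\begin{lemma}\label{calculus}
Let $1\le\nu\le N$, $\tau>0$ and $\Lambda\ge0$. If either $p\ge e^2N$ or $\tau\ge\Lambda_p$, then
$$
\min\bigl(p^{-1},\ e^{\Lambda-\tau(N+1)/(\nu+1)}\bigr)\ \le\ \frac{\nu}{N}\,e^{\Lambda-\tau}.
$$
\end{lemma}

\begin{proof}
Put $v=N/\nu$, so that $(N+1)/(\nu+1)\ge1+(v-1)/2$. The second entry of the minimum is small enough if $\tau(v-1)\ge2\log v$, and in particular if $\tau\ge2$. If $\tau<2$ and $v\le p/e^2$, the first entry is small enough. In the remaining case $N\ge v>p/e^2$, and so $\Lambda_p\le\tau<2$. This forces $p/e^2>2$. Since $(\log v)/(v-1)$ is decreasing, we have $2(\log v)/(v-1)\le4e^2(\log p)/p\le\tau$.
\end{proof}

For $P\in{\mathbb Q}_p[X]$ let $I_P=\int_{\Zp}{\rm e}(P(x))\,dx$, where ${\rm e}$ is the standard character of ${\mathbb Q}_p/\Zp$. Thus $S_m(f)=I_{p^{-m}f}$.

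\begin{proposition}\label{recursion}
Let $P\in{\mathbb Q}_p[X]$ be nonconstant of degree at most $d$. Write $P'=p^{-\mu}G$, where $G\in\Zp[X]$ has nonzero reduction $\overline G$ of degree $N$. Then
$$
|I_P|\ \le\ e^{\Lambda}\,p^{-(\mu-\mu_0)/(N+1)}
$$
holds with $(\mu_0,\Lambda)=(2,\Lambda_p)$ for every $p$, and with $(\mu_0,\Lambda)=(0,0)$ for large $p$.
\end{proposition}

\begin{proof}
We induct on $\mu$. Put $\tau=(\mu-\mu_0)(\log p)/(N+1)$. There is nothing to prove unless $\tau>\Lambda$, and then $\mu>\mu_0$. If $\mu=1$, then $p$ is large and $p(P-P(0))\in\Zp[X]$ has reduction of degree $N+1$, so \eqref{level-one} applies. We may therefore assume that $\mu\ge3$, or that $\mu=2$ and $p$ is odd. For $x,y\in\Zp$,
$$
P(x+p^{\mu-1}y)-P(x)\ =\ \sum_{j\ge1}\frac{p^{j(\mu-1)-\mu}}{j}\,G^{[j-1]}(x)\,y^j,
$$
and every term with $j\ge2$ lies in $\Zp$. Averaging over $y$, we see that a class $\alpha+p\Zp$ contributes nothing to $I_P$ unless $\alpha$ is a root of $\overline G$.

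Let $\alpha$ be a root of multiplicity $\nu$. Taylor expansion gives $G(\alpha+pX)=p^kG_\alpha(X)$, where $k\le\nu$ and $G_\alpha\in\Zp[X]$ has nonzero reduction of degree at most $k$. The polynomial $P_\alpha(X)=P(\alpha+pX)$ has $P_\alpha'=p^{-(\mu-k-1)}G_\alpha$. Hence
$$
|I_{P_\alpha}|\ \le\ e^\Lambda p^{-(\mu-k-1-\mu_0)/(k+1)}\ \le\ p\,e^{\Lambda-\tau(N+1)/(\nu+1)}.
$$
The first inequality holds by induction if $\mu-k-1\ge\mu_0$, and is trivial otherwise. The class of $\alpha$ contributes $p^{-1}I_{P_\alpha}$, which by Lemma \ref{calculus} is at most $(\nu/N)e^{\Lambda-\tau}$ in absolute value. The multiplicities $\nu$ sum to at most $N$, and the proposition follows.
\end{proof}

Apply the proposition to $P=p^{-m}f$, where $f$ is nonconstant modulo $p$. For large $p$ we have $\mu=m$ and $N+1\le d$, which proves Theorem \ref{powers}. For general $p$ we have $\mu=m-t$ with $p^t\le d$, and so
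$$
|S_m(f)|\ \le\ e^{\Lambda_p}(p^2d)^{1/d}\,p^{-m/d}.
$$
(This is trivial if $m<t+2$.) By the Chinese remainder theorem and the estimates of Chebyshev and Mertens,
$$
\log{\mathcal C}(d)\ \le\ \sum_{p<Cd\log^3d}\Bigl(\Lambda_p+\frac{\log(p^2d)}{d}\Bigr)\ \lesssim\ \log^3d.
$$
Finally, $f(x)=x(x-1)\cdots(x-d+1)$ and $q=d!$ give ${\mathcal C}(d)\ge(d!)^{1/d}\ge d/e$. This proves Corollary \ref{hua}.

\section{A structural statement for families of polynomials}\label{structure}

From now on we fix
$$
K=\lceil3e^{18}\rceil,\qquad\theta=\frac1{40K},\qquad L=\lfloor\theta p\rfloor.
$$
The next proposition says that the members of a family with sufficiently many parameters cannot all have small values.

\begin{proposition}\label{family}
Let $M,\delta,D$ be positive integers and put $B=\lceil4D(3+\log M)\rceil$. Suppose that
\begin{equation}\label{conditions}
M\le\delta\le p/4,\qquad B\le L,\qquad80KB\delta\le Mp.
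\end{equation}
Let $F\in\Fp[u,b_1,\ldots,b_M]$ have degree at most $D$ in $u$ and total degree at most $\delta$ in $b$. Suppose that $F(0,b)=0$, and that the degree $\delta$ part of the coefficient of $u$ is a nonzero scalar multiple of $b_1^\delta+\cdots+b_M^\delta$. Then there is a $b\in\Fp^M$ such that $\|F(u,b)\|>\theta$ for more than $p/2$ values $u\in\Fp$.
\end{proposition}

The proof occupies Sections \ref{first} and \ref{final}.

\section{The proof of Theorem \ref{main}}\label{proof-main}

To use Proposition \ref{family} we need a family in which {\it every} member is small. Given polynomials $g_i,h_i\in\Fp[u]$ of degree less than $r$, set
\begin{equation}\label{F-def}
F(u,b)\ =\ \sum_{i=1}^M\Bigl[f\bigl(b_i+u+u^2g_i(u)\bigr)-f\bigl(b_i+u^2h_i(u)\bigr)\Bigr].
\end{equation}

\begin{lemma}\label{amplify}
Let $p\ge3$ and $M\le p$. Suppose $|S_1(f)|^2\ge1-\eta$ with $\eta>0$, and put $V=2\eta p$. Let $r$ be a positive even integer with $(e^2r/V)^{r/2}\le p^{-16}$. Then the $g_i,h_i$ can be chosen so that
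$$
\sum_{u\in\Fp}\bigl|1-\psi(F(u,b))\bigr|^2\ \le\ 12VM\qquad\text{for every }b\in\Fp^M.
$$
\end{lemma}

\begin{proof}
Choose the $g_i,h_i$ independently and uniformly at random. For $\beta\in\Fp$ and $u\ne0$, let $\xi_{i,\beta}(u)$ be the value of $\psi$ at the $i$th bracket in \eqref{F-def}, with $b_i=\beta$. For fixed $i$ and $\beta$, the values at any $r$ distinct nonzero $u$ are independent. Each has mean $\gamma=|S_1(f)|^2$ and variance $1-\gamma^2\le2\eta$.

Let $Z$ be a fixed function on $\Fp\setminus\{0\}$ with $|Z|=1$, and put
$$
X\ =\ \sum_{u\ne0}{\rm Re}\bigl[Z(u)(\xi_{i,\beta}(u)-\gamma)\bigr].
$$
The terms have mean zero, are bounded by $2$, and have total variance at most $V$. In computing ${\mathbb E}X^r$ we may treat them as fully independent, in which case ${\mathbb E}\,e^{\pm\lambda X}\le e^{\lambda^2V}$ for $0<\lambda\le1/2$. Take $\lambda=\sqrt{r/V}<1/e$ and use $X^r\le r!\,\lambda^{-r}\cosh\lambda X$. This gives ${\mathbb E}X^r\le(e^2rV)^{r/2}$, and so
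\begin{equation}\label{tail}
{\mathbb P}(|X|>V)\ \le\ p^{-16}.
\end{equation}
Let $\Phi(Z)=\sum_{u\ne0}|1-Z(u)|^2$. If $|X|\le V$, then
\begin{equation}\label{increment}
\Phi(Z\xi_{i,\beta})\ =\ \Phi(Z)+2(1-\gamma)\sum_{u\ne0}{\rm Re}\,Z(u)-2X\ \le\ \Phi(Z)+3V.
\end{equation}
Note also that $\Phi(ZZ')^{1/2}\le\Phi(Z)^{1/2}+\Phi(Z')^{1/2}$ for unimodular $Z$ and $Z'$.

Fix $J\subseteq\{1,\ldots,M\}$ of size $n\ge1$, and fix $b\in\Fp^J$. Start with $Z=1$ and run through $i\in J$ in increasing order, forming $X$ from the current $Z$ and $\xi_{i,b_i}$. If $|X|\le V$ we {\it accept} $i$ and replace $Z$ by $Z\xi_{i,b_i}$. Otherwise we {\it reject} $i$ and leave $Z$ unchanged. The current $Z$ depends only on earlier indices. So by \eqref{tail}, the probability of at least $n/4$ rejections is at most $2^np^{-4n}$. There are at most $p^{2n}$ pairs $(J,b)$ with $|J|=n$, and $\sum_{n\ge1}(2/p^2)^n<1$. Hence we can fix the $g_i,h_i$ so that every pair $(J,b)$ has fewer than $|J|/4$ rejections.

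We claim that for all $(J,b)$,
$$
\Phi\Bigl(\prod_{i\in J}\xi_{i,b_i}\Bigr)^{1/2}\ \le\ 2\sqrt{3V|J|}.
$$
The accepted indices contribute at most $\sqrt{3V|J|}$ by \eqref{increment}. The rejected indices contribute at most $2\sqrt{3V|J|/4}$ by induction on $|J|$. This proves the claim. Now take $J=\{1,\ldots,M\}$ and note that $F(0,b)=0$.
\end{proof}

We now prove Theorem \ref{main}. By \eqref{weil} we may assume $d\ge\sqrt p/2$. Put $k=p/d\ge c^{-1}\log^2p$, and observe that $p$, $d$ and $k$ are all large when $c$ is small. Choose
$$
r=2\Bigl\lceil\frac{32\log p}{\log k}\Bigr\rceil,\quad D=(r+1)d,\quad\delta=d-1,\quad M=\lceil C_1\kappa\log2\kappa\rceil,\quad\eta=\frac{\theta^2}{3M}.
$$
Since $Dd/p\lesssim\kappa$, we have $B\delta/p\lesssim\kappa\log2M$. So the last condition in \eqref{conditions} holds for a sufficiently large absolute constant $C_1$, which we now fix. Next,
$$
M\ \lesssim\ \frac{d^2\log^2p}{p}\ \le\ cd\qquad\text{and}\qquad B\ \lesssim\ d\log^2p\ \le\ cp,
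$$
so the other conditions in \eqref{conditions} hold when $c$ is small. Moreover
$$
V\ =\ 2\eta p\ \gtrsim\ \frac{k^2}{\log^2p}\ \ge\ c^{-3/2}\sqrt k\,\log p.
$$
For small $c$ this gives $V\ge e^2r\sqrt k$, and therefore $(e^2r/V)^{r/2}\le k^{-r/4}\le p^{-16}$.

Suppose that $|S_1(f)|^2\ge1-\eta$, and let $F$ be given by Lemma \ref{amplify}. Its degree in $u$ is at most $D$. Its degree in $b$ is at most $\delta$, because the terms $b_i^d$ cancel. It vanishes at $u=0$, and the coefficient of $u$ is $\sum_if'(b_i)$. So Proposition \ref{family} applies to $F$. But $|1-\psi(x)|\ge4\|x\|$, and hence for every $b$ the number of $u$ with $\|F(u,b)\|>\theta$ is at most
$$
\frac{12VM}{16\theta^2}\ =\ \frac p2.
$$
This is a contradiction. Therefore $|S_1(f)|\le1-\eta/2$, which gives \eqref{main-bound}.

\section{Proof of Proposition \ref{family} -- the first part}\label{first}

Suppose the conclusion fails. Identify integers with their residues modulo $p$. Then
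\begin{equation}\label{small}
\text{for every }b\in\Fp^M,\ \ F(u,b)\in[-L,L]\ \text{ for at least }p/2\text{ values }u\in\Fp.
\end{equation}
We regard $F$ as an element of the ring ${\mathcal R}={\mathcal F}[u]$. Put $Y=K(4L+1)$, so that
\begin{equation}\label{Y}
Y\le5KL\le p/8\qquad\text{and}\qquad B+Y<p/4.
\end{equation}

\begin{lemma}\label{auxiliary}
There is a nonzero $Q\in{\mathcal R}[y]$, of degree less than $Y$ in $y$ and at most $B\delta$ in $b$, such that $Q(a+F)=0$ in ${\mathcal R}$ for every integer $a\in[-L,L]$.
\end{lemma}

The point is the degree in $b$. For the obvious choice $\prod_a(y-a-F)$, the corresponding bound would be $(2L+1)\delta$.

Let $z=u^p-u$, and let $F_j$ be the $j$th Hasse derivative of $F$ in $u$. Each $F_j$ has degree at most $D$ in $u$ and at most $\delta$ in $b$. Since $u^p=u+z$,
\begin{equation}\label{w}
w\ :=\ F(u,b)-F(u^p,b)\ =\ -\sum_{j\ge1}F_jz^j.
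\end{equation}

\subsection*{The first step: a space of coefficients}
Consider formal monomials in the symbols $z,F_1,\ldots,F_M,b_1,\ldots,b_M,u$, with weights
$$
{\rm wt}(z)=16,\qquad{\rm wt}(F_j)=j,\qquad{\rm wt}(b_i)=M/\delta,\qquad{\rm wt}(u)=M/D.
$$
Each monomial has a value in ${\mathcal R}$. Let ${\mathcal R}_W$ be the span of the values of the monomials of weight at most $W$. For $j>M$, expanding $F_j$ in $u$ and $b$ shows that $F_j\in{\mathcal R}_{2M}$. Hence
\begin{equation}\label{Fj-weight}
F_j\in{\mathcal R}_{2j}\qquad\text{for all }j\ge1.
\end{equation}

Order the monomials by weight, breaking ties lexicographically. Call a monomial {\it standard} if its value is not in the span of the values of smaller monomials. The standard monomials of weight at most $W$ give a basis of ${\mathcal R}_W$. Every divisor of a standard monomial is standard.

Give each standard monomial ${\mathfrak m}$ the probability $\Omega^{-1}e^{-{\rm wt}({\mathfrak m})/D}$, where $\Omega<\infty$ is the normalising constant. Let $x$ be a symbol of weight $\omega$. Dividing by $x^n$ shows that the probability that $x^n$ divides ${\mathfrak m}$ is at most $e^{-n\omega/D}$. So the exponent $n_x$ of $x$ in ${\mathfrak m}$ satisfies
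$$
{\mathbb E}\,n_x\ \le\ (e^{\omega/D}-1)^{-1}\ \le\ D/\omega.
$$
In particular ${\mathbb E}\,n_z\le D/16$, and the quantity
$$
\rho\ =\ \sum_{j=1}^Mn_{F_j}+\frac1\delta\sum_{i=1}^Mn_{b_i}+\frac{n_u}{D}
$$
has ${\mathbb E}\,\rho\le D(3+\log M)\le B/4$. Call a standard monomial {\it good} if $n_z\le D/4$ and $\rho\le B$. By Markov's inequality, the good monomials have probability at least $1/2$. The value of a good monomial satisfies
\begin{equation}\label{degrees}
\deg_b\ \le\ B\delta\qquad\text{and}\qquad\deg_u\ \le\ pD/4+BD.
\end{equation}

Let ${\mathcal V}_W$ be the span of the values of the good monomials of weight at most $W$. Then
$$
\int_0^\infty e^{-W/D}\dim{\mathcal V}_W\,dW\ \ge\ \frac{D\Omega}{2},\qquad
\int_0^\infty e^{-W/D}\dim{\mathcal R}_{W+18D}\,dW\ \le\ e^{18}D\Omega.
$$
Since $K>2e^{18}$, we can fix $W$ such that
\begin{equation}\label{growth}
\dim{\mathcal R}_{W+18D}\ <\ K\dim{\mathcal V}_W.
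\end{equation}

\subsection*{The second step: interpolation}
For $y_0\in\Fp$, we use \eqref{w} to expand
$$
(y_0+w)^l\ =\ \sum_{t\ge0}z^tE_{l,t}(y_0),
$$
where $E_{l,t}(y_0)$ is a linear combination of products $F_{j_1}\cdots F_{j_n}$ with $j_1+\cdots+j_n=t$. By \eqref{Fj-weight}, $z^tE_{l,t}(y_0)\in{\mathcal R}_{18t}$. We look for $Q=\sum_{l<Y}q_ly^l$, with $q_l\in{\mathcal V}_W$, such that
$$
\sum_{l<Y}q_l\sum_{t<D}z^tE_{l,t}(y_0)\ =\ 0\qquad\text{for all integers }y_0\in[-2L,2L].
$$
There are $4L+1$ equations, each with values in ${\mathcal R}_{W+18D}$. The space of unknowns has dimension $K(4L+1)\dim{\mathcal V}_W$. So \eqref{growth} gives a nonzero solution $Q$, and it satisfies
\begin{equation}\label{vanish}
Q(y_0+w)\ \in\ z^D{\mathcal R}\qquad\text{for }y_0\in[-2L,2L].
\end{equation}

\subsection*{The third step: counting zeros}
Fix $b\in\Fp^M$ and $a\in[-L,L]$. Let $G\in\Fp[u]$ be the value of $Q(a+F)$ at $b$. Suppose $u_0\in\Fp$ has $F(u_0,b)\in[-L,L]$, and put $y_0=a+F(u_0,b)$. Since $u^p-u_0=(u-u_0)^p$, we have
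$$
a+F(u,b)\ =\ a+F(u^p,b)+w\ \equiv\ y_0+w\quad{\rm mod}\ (u-u_0)^p.
$$
As $D\le B<p$, \eqref{vanish} shows that $G$ vanishes to order at least $D$ at $u_0$. So by \eqref{small}, $G$ has at least $pD/2$ zeros counted with multiplicity. But \eqref{degrees} and \eqref{Y} give
$$
\deg G\ \le\ pD/4+BD+YD\ <\ pD/2.
$$
Hence $G=0$. This holds for every $b$, and Lemma \ref{auxiliary} is proved.

\section{Proof of Proposition \ref{family} -- the final part}\label{final}

We now show that no polynomial $Q$ as in Lemma \ref{auxiliary} exists. Write
$$
Q\ =\ \sum_{n\ge0}u^nQ_n(y),\qquad Q_n\in{\mathcal F}[y].
$$
Since $u$ is not a zero divisor in ${\mathcal R}$, we may divide by a power of $u$ and assume $Q_0\ne0$. Put
$$
\Delta\ =\ \max_{n:\,Q_n\ne0}\bigl(\deg_bQ_n-n\delta\bigr),
$$
so that $0\le\Delta\le B\delta$. Let $P_n(y)$ be the class of $Q_n(y)$, with coefficients in ${\mathcal A}_{\Delta+n\delta}$. Some $P_n$ is nonzero, and $P_n=0$ for $n>B$.

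Write $F=\sum_{j\ge1}\phi_j(b)u^j$, and let $\vartheta\in{\mathcal A}_\delta$ be the class of $\phi_1$. By hypothesis $\vartheta$ is a nonzero scalar multiple of $\sum b_i^\delta$. The coefficient of $u^m$ in $Q(a+F)$ is the sum of the terms
$$
Q_n^{[i]}(a)\,\phi_{j_1}\cdots\phi_{j_i},\qquad n+j_1+\cdots+j_i=m,\quad j_1,\ldots,j_i\ge1.
$$
Such a term has degree at most $\Delta+(n+i)\delta$. This is less than $\Delta+m\delta$ unless $j_1=\cdots=j_i=1$. Taking classes in ${\mathcal A}_{\Delta+m\delta}$, we find that
\begin{equation}\label{top}
\sum_{n\le\min(m,B)}\vartheta^{m-n}P_n^{[m-n]}(a)\ =\ 0
\end{equation}
for every $m\ge0$ and $a\in[-L,L]$.

By Lemma \ref{lefschetz} and \eqref{conditions}, multiplication by $\vartheta$ is injective on ${\mathcal A}_j$ for $j\le20KB\delta$. Hence the polynomials $R_n=\vartheta^{B-n}P_n$, $0\le n\le B$, are not all zero. Their coefficients lie in ${\mathcal A}_{\Delta+B\delta}$, and $\Delta+B\delta\le2B\delta$. Multiply \eqref{top} by $\vartheta^B$ and then cancel $\vartheta^m$. We obtain
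\begin{equation}\label{cancelled}
\sum_{n\le\min(m,B)}R_n^{[m-n]}(a)\ =\ 0\qquad\text{for }m<18KB.
\end{equation}

Choose a linear functional on ${\mathcal A}_{\Delta+B\delta}$ which does not annihilate all the coefficients of the $R_n$, and apply it to $\sum_nu^nR_n(y)$. The result is a nonzero $R\in\Fp[u,y]$ with $\deg_uR\le B$ and $\deg_yR<Y$. By \eqref{cancelled}, $u^{18KB}$ divides $R(u,a+u)$ for $2L+1$ values of $a$. Now Lemma \ref{lines}, \eqref{Y} and the inequality $B\le L$ give
$$
18KBL\ <\ (2L+1-B)\,18KB\ \le\ 2BY+Y+B(2L+1)\ \le\ 15KBL+3BL.
$$
This is impossible, and Proposition \ref{family} is proved.

\section{Proof of Lemma \ref{lefschetz}}\label{lef-proof}

We follow the classical ${\mathfrak{sl}}_2$ argument (see \cite{P}), checking that no factor vanishes modulo $p$.

Put $x_i=b_i^\delta$ and $\vartheta=\sum x_i$. For each choice of residues $0\le\rho_i<\delta$, consider the span of the monomials
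$$
\prod_ib_i^{\rho_i}x_i^{n_i},\qquad0\le n_i\le e_i:=\lfloor(p-1-\rho_i)/\delta\rfloor.
$$
The ring ${\mathcal A}$ is the direct sum of these spaces and $\vartheta$ preserves each of them, so we may work in one. Put $\sigma=\sum e_i$. Since $p/(2\delta)\le p/\delta-2<e_i<p/\delta$ and $M\le\delta$, we have
$$
Mp/(2\delta)\ <\ \sigma\ <\ p.
$$
An element $v$ of this space which lies in ${\mathcal A}_j$ is homogeneous in the $x_i$, of degree $n\le j/\delta$. So $j\le Mp/4$ implies $2n<\sigma$.

Let $T=\sum_iT_i$, where $T_i$ acts on the factor $x_i^s$ by $T_ix_i^s=s(e_i+1-s)x_i^{s-1}$. A direct calculation shows that $T\vartheta-\vartheta T$ acts in degree $s$ as the scalar $\sigma-2s$. If $\vartheta v=0$, it follows by induction on $l\ge1$ that
$$
\vartheta\,T^lv\ =\ -l(\sigma-2n+l-1)\,T^{l-1}v.
$$
For $1\le l\le n+1$, both $l$ and $\sigma-2n+l-1$ lie between $1$ and $\sigma$, so they are nonzero in $\Fp$. Since $T^{n+1}v=0$, descending on $l$ gives $v=0$.

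\section{Proof of Lemma \ref{lines}}\label{lines-proof}

We work over an algebraic closure of $\Fp$. Discard the values $a$ for which $y-u-a$ divides $R$. There are at most $B$ of them; let ${\mathcal Z}$ be the set of those that remain. For a factor $P$ of $R$ and $a\in{\mathcal Z}$, let $o_a(P)$ be the order of vanishing of $P(u,a+u)$ at $u=0$. This is finite and additive in $P$. It suffices to show that every irreducible factor $P$, with degrees $\alpha$ in $u$ and $\beta$ in $y$, satisfies
\begin{equation}\label{factor}
\sum_{a\in{\mathcal Z}}o_a(P)\ \le\ 2\alpha\beta+\beta+\alpha N.
\end{equation}
Indeed, summing \eqref{factor} over the factors of $R$ with multiplicity gives the lemma.

If $P$ is a scalar multiple of $u$, then \eqref{factor} is clear. Otherwise $P(0,y)\ne0$, and so $o_a(P)>0$ for at most $\beta$ values of $a$. Put $P^*=\partial_uP+\partial_yP$.

Suppose $P^*=0$. Then $P(u,x+u)$ has zero derivative in $u$ and degree at most $B+Y<p$, so it does not depend on $u$. Being irreducible, $P$ is a scalar multiple of $y-u-a_0$ with $a_0\notin{\mathcal Z}$, and the left side of \eqref{factor} is zero.

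Suppose $P^*\ne0$. It has smaller total degree than $P$, so the two are coprime. Since $P^*(u,a+u)$ is the derivative of $P(u,a+u)$, both polynomials vanish to order at least $o_a(P)-1$ along the line $y=a+u$ at the point $(0,a)$. Their intersection multiplicity there is therefore at least $o_a(P)-1$. By B\'ezout's theorem on ${\mathbb P}^1\times{\mathbb P}^1$, these multiplicities sum to at most $2\alpha\beta$. This proves \eqref{factor}, and completes the proof of Lemma \ref{lines} and of Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{B} J. Bourgain, {\it Mordell's exponential sum estimate revisited}, J. Amer. Math. Soc. {\bf 18} (2005), 477--499.

\bibitem{BGK} J. Bourgain, A. A. Glibichuk and S. V. Konyagin, {\it Estimates for the number of sums and products and for exponential sums in fields of prime order}, J. London Math. Soc. {\bf 73} (2006), 380--398.

\bibitem{BCPZZ} J. Brakensiek, Y. Chen, A. Putterman, Z. Zhang and K. Z. Zheng, {\it Algorithmic list decoding of Reed--Solomon codes up to capacity}, arXiv:2609.08005.

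\bibitem{C} T. Cochrane, {\it Exponential sum bound of Mordell and Hua}, Acta Arith. {\bf 218} (2025), 137--174.

\bibitem{CKOSW} T. Cochrane, K. Kydoniatis, M. Ostergaard, C. Spencer and K. Wilson, {\it Solutions to the polynomial congruence $f_1(x_1)+\cdots+f_n(x_n)\equiv c$ mod $q$ with restricted variables}, arXiv:2612.04109.

\bibitem{H} L. K. Hua, {\it On an exponential sum}, J. Chinese Math. Soc. {\bf 2} (1940), 301--312.

\bibitem{L} M. Lewko, {\it A Szemer\'edi--Trotter theorem in arbitrary fields}, arXiv:2609.27023.

\bibitem{LV} J. H. Loxton and R. C. Vaughan, {\it The estimation of complete exponential sums}, Canad. Math. Bull. {\bf 28} (1985), 440--454.

\bibitem{P} R. A. Proctor, {\it Solution of two difficult combinatorial problems with linear algebra}, Amer. Math. Monthly {\bf 89} (1982), 721--734.

\bibitem{Ste} S. B. Stechkin, {\it An estimate of a complete rational trigonometric sum}, Trudy Mat. Inst. Steklov. {\bf 143} (1977), 188--207.

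\bibitem{Stp} S. A. Stepanov, {\it The number of points of a hyperelliptic curve over a finite prime field}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 33} (1969), 1171--1181.

\bibitem{W} J. Wright, {\it The $H$ and $J$ functional in the theory of complete exponential sums}, arXiv preprint, 2020.

\end{thebibliography}

\end{document}
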